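# No approximation scheme for matching size in the single pass semi-streaming model

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how accurately the *size* of a maximum matching in an $n$-vertex graph can be estimated in one pass over the edges with $\tilde O(n)$ space. Algorithms that must output a matching are now well understood, but the lower bounds for them do not apply to algorithms that output only a number. For estimation to a fixed accuracy, the known superlinear lower bounds assume that Ruzsa–Szemerédi graphs with polynomially many linear-size induced matchings exist, which is a long-standing open question. It has therefore remained possible that a $(1-\epsilon)$-estimate can be computed in $\tilde O(n)$ space for every fixed $\epsilon>0$.

We rule this out unconditionally. Every randomized single pass algorithm that estimates the maximum matching size of a bipartite graph to within a constant factor better than $6/7$ needs $n^{1+\Omega(1/\log\log n)}$ bits of space. The same bound holds for factors better than $9/10$ in the vertex arrival model.

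The proof uses Kapralov's hypercube construction [SODA'13] twice. Its version with coordinate directions, combined with moment matching, gives a gadget whose matching size changes by a constant fraction of its vertices while any $k$ of its input bits reveal nothing. Its nested version with nearly orthogonal directions hides the input bits of these gadgets from the algorithm.

## 1 Introduction

A semi-streaming algorithm [FKM+05] reads the edges of an $n$-vertex graph in adversarial order and uses $\tilde O(n)=n\log^{O(1)}n$ bits of memory. This is enough to write down a solution to most graph problems, but not enough to store the graph. Often only the value of an optimal solution is needed. Computing the value can be much easier than finding the solution, since a small sample may show that a structure is present without locating most of it.

This paper concerns the size $\mu(G)$ of a maximum matching. For $\alpha\le 1$, an *$\alpha$-estimate* is a number $\hat\mu$ with $\alpha\mu(G)\le\hat\mu\le\mu(G)$.

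### 1.1 Matching size in the streaming model

The greedy algorithm finds a $1/2$-approximate matching in one pass. In the *vertex arrival* model, the graph is bipartite and each vertex of one side arrives with all of its edges. There the ratio $1-1/e$ is achievable [KVV90, GKK12].

Goel, Kapralov and Khanna [GKK12] showed that a semi-streaming algorithm cannot *find* a better than $2/3$-approximate matching. Kapralov improved this to $1-1/e$, even for vertex arrivals [Kap13], and later to $1/(1+\ln 2)$ for edge arrivals [Kap21]. These proofs hide an important set of edges among $n^{o(1)}$ candidates. The algorithm cannot store most of that set, but it can afford a large sample from every candidate. The proofs therefore give no lower bound for estimation.

For estimation, Esfandiari et al. [EHL+15] showed that beating $2/3$ requires $\Omega(\sqrt n)$ space. Bury and Schwiegelshohn [BS15] showed that a $(1-\epsilon)$-estimate requires $n^{1-O(\epsilon)}$ space. The work closest to ours is that of Assadi, Khanna and Li [AKL17], who raised the latter bound to
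$$\mathrm{RS}(n)\cdot n^{1-O(\epsilon)}. \tag{1}$$
Here $\mathrm{RS}(n)$ is the largest number of edge-disjoint induced matchings of linear size in an $n$-vertex graph.

The known construction gives $\mathrm{RS}(n)\ge n^{\Omega(1/\log\log n)}$ [FLN+02]. With this value, (1) is superlinear only for $\epsilon=O(1/\log\log n)$. For fixed $\epsilon$ it is superlinear only if $\mathrm{RS}(n)$ grows polynomially. The multipass lower bound of Assadi and Sundaresan [AS23] for estimation also assumes polynomial growth. To our knowledge, the following question was open:

> Can a single pass semi-streaming algorithm compute a $(1-\epsilon)$-estimate of the maximum matching size for every fixed $\epsilon>0$?

**Recent work.** Assadi, Jiang and Xiang [AJX26a, AJX26b] proved that the ratio $1/2$ is optimal for finding a matching in one pass. Liu, Naidu, Nguyen and Sundaresan [LNNS26] proved unconditionally that finding a $(1-\epsilon)$-approximate matching takes $\Omega(\log(1/\epsilon))$ passes. Both bounds are for algorithms that output the matching. For randomly ordered streams, Farhadi, Hajiaghayi and Mahdavi [FHM26] gave a one-pass $(1-\epsilon)$-approximation.

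### 1.2 Our results

We answer the question in the negative, with no assumption on $\mathrm{RS}(n)$.

**Theorem 1.** *Fix $\epsilon>0$. A randomized single pass algorithm that outputs a $(6/7+\epsilon)$-estimate of $\mu(G)$ with probability at least $2/3$ on every $n$-vertex bipartite graph must use $n^{1+\Omega_\epsilon(1/\log\log n)}$ bits of space.*

**Theorem 2.** *The same space bound holds for $(9/10+\epsilon)$-estimates in the vertex arrival model.*

By König's theorem, both results also apply to the size of a minimum vertex cover. We do not determine the optimal constants. They lie in $[1/2,\,6/7]$ for edge arrivals and in $[1-1/e,\,9/10]$ for vertex arrivals.

Our method also removes the polynomial loss from (1), whatever the true value of $\mathrm{RS}(n)$ is.

**Theorem 3.** *Fix $\rho>0$. Suppose that a bipartite graph with $N$ vertices on each side is the union of $t$ edge-disjoint induced matchings of size $\rho N$, where $N$ is sufficiently large. Then computing a $(1-\rho/7)$-estimate in one pass, with probability at least $2/3$, on bipartite graphs with $12N$ vertices requires $tN\cdot 2^{-O(\log^{5/6}N)}$ bits.*

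**Techniques.** We follow the outline of [AKL17]. The stream first encodes $t$ long bit strings. It then selects one of them and attaches a gadget to each of many random groups of its bits. A semi-streaming algorithm can remember about a $1/t$ fraction of each string. So a gadget must reveal nothing to someone who sees $k\approx\log n/\log t$ of its bits. With known Ruzsa–Szemerédi graphs, $k$ is unbounded. The parity gadgets of [BS15, AKL17] then change the matching size by only an $O(1/k)$ fraction.

Our main ingredient is a gadget whose gap does not shrink with $k$. It comes from the toy instance of [Kap13], in which edges run along the axis-parallel lines of a hypercube. There, a condition on one coordinate separates the endpoints only of edges in that direction. We place a sparse random condition on *every* coordinate. The matching size then measures how many of the conditions are nonempty, while each vertex sees just one entry of each condition.

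This turns matching size into a support size problem, to which moment matching [RRSS09, WY19] applies. Pairs of graphs with equal small-subgraph statistics and different matching sizes appear in [KMNT20]. Here we need something different: one fixed graph, known to the algorithm, with only one hidden bit per vertex.

To hide the bits we use the nested multi-phase construction of [Kap13]. We add a cyclic relabelling between phases, in the spirit of [Kap21, AJX26a]. The resulting phase sizes are a weighted variant of those in the $2-\sqrt2$ online instance of [HPT+19].

The analysis uses the Fourier method of [GKK+07, VY11]. Our two gadget distributions are not $k$-wise uniform, so we first apply a hybrid argument related to the padding in [CGSV21].

**Organization.** Section 2 constructs the gadget, which is already a hard instance for a toy class of algorithms. Section 3 embeds it in a stream and proves Theorems 1 and 3. Section 4 treats vertex arrivals. The Fourier-analytic lemma is proved in Appendix A. Logarithms are to base 2.

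## 2 A toy construction

Consider the following toy problem. A bipartite graph $Q$ on a vertex set $V$ is known, and a coloring $\sigma\in\{0,1\}^V$ is hidden. Let $Q(\sigma)$ be the subgraph of edges whose endpoints have different colors. An algorithm may read the colors of $k$ vertices and must estimate $\mu(Q(\sigma))$. We show that it cannot tell a nearly perfect matching from a nearly empty one.

### 2.1 Construction of the graph

Fix an integer $k\ge2$ and let $d=k^4$. One side of $Q$ consists of the *points* $x\in[d]^d$. The other side consists of the axis-parallel *lines*. A line is specified by a direction $j\in[d]$ and by the values $x_{-j}$ of the other coordinates. Each point is adjacent to the $d$ lines through it. Both sides have $d^d$ vertices, and we write
$$s=|V|=2d^d .$$

A matrix $\xi\in\{0,1\}^{d\times d}$ defines a coloring $\sigma_\xi$ by
$$\sigma_\xi(x)=\bigoplus_{i\in[d]}\xi_{i,x_i},\qquad \sigma_\xi(j,x_{-j})=\bigoplus_{i\ne j}\xi_{i,x_i}.$$
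Two properties are immediate.

- **(Q1)** The edge between a point $x$ and its line in direction $j$ belongs to $Q(\sigma_\xi)$ if and only if $\xi_{j,x_j}=1$.
- **(Q2)** The color of any one vertex depends on at most one entry in each row of $\xi$.

### 2.2 Two distributions and their analysis

Following [BIVW16], call two distributions on $\{0,1\}^V$ *$k$-wise indistinguishable* if their marginals agree on every set of at most $k$ coordinates. We start with a standard moment matching argument.

**Lemma 4.** *Let $\theta=k^{-3}$. There are probability measures $\nu_0,\nu_1$ on $[0,1]$ with the same first $k$ moments such that $\nu_0(\{0\})\ge1-1/k$ and $\nu_1(\{\theta\})\ge1-1/k$.*

**Proof.** The Markov brothers' inequality states that $\max_{[0,1]}|q'|\le2k^2\max_{[0,1]}|q|$ for every real polynomial $q$ of degree at most $k$. So on these polynomials the functional $q\mapsto q(\theta)-q(0)$ has norm at most $2k^2\theta=2/k$.

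By the Hahn–Banach and Riesz representation theorems, this functional is integration against a signed measure $\tau=\tau^+-\tau^-$ on $[0,1]$ of total variation at most $2/k$. Taking $q=1$ shows that $\tau^+$ and $\tau^-$ have the same mass $\eta\le1/k$. With $\delta_y$ denoting the point mass at $y$, the measures
$$\nu_0=\frac{\delta_0+\tau^+}{1+\eta},\qquad \nu_1=\frac{\delta_\theta+\tau^-}{1+\eta}$$
have the required properties. ∎

For $\beta\in\{0,1\}$ we define a distribution $\mathcal D_\beta$ on colorings as follows.

- With probability $1/k$, output a uniformly random coloring.
- Otherwise, draw $\theta_1,\dots,\theta_d$ independently from $\nu_\beta$. Set each entry $\xi_{j,a}$ to $1$ independently with probability $\theta_j$, and output $\sigma_\xi$.

The first case is needed only in Appendix A.

**Theorem 5.** *The distributions $\mathcal D_0$ and $\mathcal D_1$ are $k$-wise indistinguishable, and*
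$$\mathbb E_{\sigma\sim\mathcal D_0}\,\mu(Q(\sigma))\le\frac2k\cdot\frac s2,\qquad \mathbb E_{\sigma\sim\mathcal D_1}\,\mu(Q(\sigma))\ge\Big(1-\frac4{\sqrt k}\Big)\frac s2 .$$

**Proof.** *Indistinguishability.* By (Q2), the colors of $k$ fixed vertices depend on at most $k$ fixed entries in each row. Any $\ell\le k$ entries of a row show a given pattern with $i$ ones with probability $\int y^i(1-y)^{\ell-i}\,d\nu_\beta(y)$. By Lemma 4 this does not depend on $\beta$. Since the rows are independent, the claim follows.

*The case $\beta=0$.* By (Q1), the lines whose direction is a nonzero row of $\xi$ form a vertex cover of $Q(\sigma_\xi)$. Each row is nonzero with probability at most $1/k$, so this cover has expected size at most $d^d/k$. The uniformly random coloring contributes at most another $d^d/k$ to the expectation.

*The case $\beta=1$.* Let $\xi^*$ have independent entries, each equal to $1$ with probability $\theta$. By (Q1), the degree of every point and every line in $Q(\sigma_{\xi^*})$ is binomial, with mean $d\theta=k$ and variance at most $k$.

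Give each edge weight $1/k$. Then, at each vertex of total weight above $1$, decrease incident weights until the excess is gone. The result is a fractional matching of expected size at least
$$d^d-\sum_{v\in V}\mathbb E\,\big|\deg(v)/k-1\big|\ \ge\ (1-2/\sqrt k)\,d^d .$$
Since $Q$ is bipartite, this is also a lower bound on $\mathbb E\,\mu(Q(\sigma_{\xi^*}))$.

We can couple $\xi$ with $\xi^*$ so that each row differs with probability at most $1/k$. By (Q1), changing a row affects only the edges at the $d^{d-1}$ lines of one direction. So the expected loss is at most $d^d/k$. The uniformly random coloring loses at most another $d^d/k$. ∎

## 3 The single pass lower bound

We now hide the colorings of many copies of $Q$ in a stream. Section 3.1 builds the host graphs that carry the hidden bits. Section 3.2 defines the input, and Section 3.3 shows that a small space algorithm cannot recover $\beta$.

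### 3.1 Construction of host graphs

**Definition 6 (Host).** A *host* with $P$ phases and $t$ bundles per phase consists of a set $A$ of *anchors*, a set $B$ of *partners*, and the following data for every $J=(J_1,\dots,J_P)\in[t]^P$:

- pairwise disjoint *bundles* $E_{p,j}\subseteq A\times B$ for $p\in[P]$ and $j\in[t]$, where $E_{p,j}$ depends on $J$ only through $J_{<p}$;
- sets $Z_A\subseteq A$ and $Z_B\subseteq B$;
- pairwise disjoint sets $F_1,\dots,F_P\subseteq A\setminus Z_A$, whose union is denoted by $F$.

Call an edge *exposed* if it has no endpoint in $Z_A\cup Z_B$. We require:

- **(H1)** If an edge of $E_{p,j}$ is exposed, then $j=J_p$ and its anchor lies in $F_p$.
- **(H2)** Some matching of exposed edges covers $F$.
- **(H3)** The numbers $r=|F|$ and $z=2|Z_A|+|Z_B|$ do not depend on $J$.

A good host has $z$ small compared with $r$. Ours will have $z\approx2r$.

**Parameters.** Fix an integer $h\ge2$. Let $\delta=1/(3h^2)$, let $w$ be a large multiple of $1/\delta$, and let $m=2w/\delta$. There are $P=2h$ phases. Put $c_p=3h+1-p$, so that $c_p$ decreases from $3h$ to $h+1$. We use nearly orthogonal vectors, as in [FLN+02, GKK12, Kap13].

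**Lemma 7.** *For $t=\lfloor e^{\delta w/12}\rfloor$ there are vectors $u_1,\dots,u_t\in\{0,1\}^m$ of weight $w$ such that $\langle u_i,u_j\rangle\le\delta w$ for all $i\ne j$.*

**Proof.** Split $[m]$ into $w$ groups of size $2/\delta$. Let each vector choose one uniformly random position in each group. An inner product of two vectors is binomial with mean $\delta w/2$. By the Chernoff bound it exceeds $\delta w$ with probability at most $e^{-\delta w/6}$. A union bound over the fewer than $t^2$ pairs completes the proof. ∎

**Nested sets.** Let
$$T=\prod_{p=1}^P\mathbb Z_{c_pw}^{\,m},$$
and write $y\in T$ in blocks as $(y_1,\dots,y_P)$. Define
$$\lambda_{p,j}(y)=\langle y_p,u_j\rangle\bmod c_pw\ \in\{0,\dots,c_pw-1\}.$$

We define sets $T=T_0\supseteq T_1\supseteq\dots\supseteq T_P$, together with a rank function on each. Start with $\mathrm{rk}_0\equiv0$. For $y\in T_{p-1}$ and $j\in[t]$, the *class* of $y$ is
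$$\mathrm{cl}_{p,j}(y)=\big(\mathrm{rk}_{p-1}(y)+\lfloor\lambda_{p,j}(y)/w\rfloor\big)\bmod c_p .$$
Then set
$$T_p=\{y\in T_{p-1}:\mathrm{cl}_{p,J_p}(y)\ne c_p-1\},\qquad \mathrm{rk}_p(y)=\mathrm{cl}_{p,J_p}(y)\ \text{ for } y\in T_p .$$
Membership in $T_p$ and the value of $\mathrm{rk}_p$ depend only on $y_1,\dots,y_p$ and $J_1,\dots,J_p$.

Let $u_j^{(p)}\in T$ have $u_j$ in block $p$ and zeros elsewhere. Adding $u_j^{(p)}$ to a point of $T_{p-1}$ keeps it in $T_{p-1}$. It increases $\mathrm{cl}_{p,j}$ by one modulo $c_p$, and it preserves $\lambda_{p,j}\bmod w$.

**Vertices and edges.** The anchors are $A=T\times[h]$, so there are $h$ anchors over each point. The partners are the pairs $(p,x)$ with $p\in[P]$ and $x\in T_{p-1}$. By (2) below, $|T_{p-1}|$ does not depend on $J$. Listing $T_{p-1}$ in lexicographic order therefore identifies the partners with a fixed set $B$.

The bundle $E_{p,j}$ is defined as follows. For $x\in T_{p-1}$, let $i=c_p-1-\mathrm{cl}_{p,j}(x)$. If $i\ge1$, join $(p,x)$ to all $h$ anchors over $x+i\,u_j^{(p)}$. Different phases use different partners, and different vectors $u_j$ have different supports. So the bundles are disjoint.

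Call $y$ *$p$-safe* if $\lambda_{p,J_p}(y)\bmod w<(1-1/h)w$. Define
$$Z_A=T_P\times[h],\qquad B\setminus Z_B=\{(p,x):x\in T_P\text{ and $x$ is $p$-safe}\},$$
$$F_p=\{y\in T_{p-1}\setminus T_p:\ y\text{ is $p$-safe}\}\times[h].$$

**Claim 8.** *Property (H1) holds.*

**Proof.** Consider an edge of $E_{p,j}$ from a partner $(p,x)\notin Z_B$ to an anchor over $y=x+i\,u_j^{(p)}$. Then $x$ lies in $T_P$ and is $p$-safe.

Suppose that $j\ne J_p$. Moving from $x$ to $y$ adds $i\langle u_j,u_{J_p}\rangle\in[0,w/h]$ to $\lambda_{p,J_p}$. Since $x$ is $p$-safe, $\lfloor\lambda_{p,J_p}/w\rfloor$ does not change. The other blocks of $x$ and $y$ agree, so the two points have the same rank in every phase. Hence $y\in T_P$, and the edge is not exposed.

If $j=J_p$, then $y$ is $p$-safe and has class $c_p-1$. So the anchor lies in $F_p$. ∎

**Claim 9.** *The exposed edges form vertex-disjoint copies of $K_{h,h}$ that cover $F$ and $B\setminus Z_B$. In particular, (H2) holds and $|B\setminus Z_B|=|F|$.*

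**Proof.** Let $y\in T_{p-1}\setminus T_p$ be $p$-safe. The partners joined in $E_{p,J_p}$ to the anchors over $y$ are the pairs $(p,x^i)$ with
$$x^i=y-i\,u_{J_p}^{(p)},\qquad 1\le i\le c_p-1 .$$
These points are $p$-safe and lie in $T_p$. They take each rank $0,\dots,c_p-2$ exactly once, and they agree on all blocks after the $p$-th.

If $p<P$, phase $p+1$ adds the same number to all of these ranks modulo $c_{p+1}=c_p-1$. So exactly one of the points is missing from $T_{p+1}$, and the others again take each possible rank once. By induction, exactly $c_P-1=h$ of the points lie in $T_P$. These $h$ partners and the $h$ anchors over $y$ form a $K_{h,h}$ of exposed edges.

Each partner $(p,x)\notin Z_B$ is joined in $E_{p,J_p}$ to the anchors over exactly one point. By Claim 8 these are all of its exposed edges. So it belongs to exactly one of these copies. ∎

**Sizes of the sets.** For a uniformly random $y\in T$, the value $\lambda_{p,J_p}(y)$ is uniform and independent of $y_1,\dots,y_{p-1}$. Hence phase $p$ removes a $1/c_p$ fraction of $T_{p-1}$, and a $1-1/h$ fraction of the removed points are $p$-safe. This gives
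$$|T_{p-1}|=\frac{c_p}{3h}|T|,\qquad |Z_A|=\frac h3|T|,\qquad |B|=\frac{4h+1}3|T|,\qquad r=\frac{2(h-1)}3|T| . \tag{2}$$
Together with Claim 9, we obtain (H3) and
$$z+r=2|Z_A|+|B|=\frac{6h+1}{3}|T| . \tag{3}$$

### 3.2 The input distribution

Fix any host with $r$ sufficiently large. In this subsection and the next, asymptotic notation refers to $r\to\infty$. We use the graph $Q$ with $k=\lfloor\log^{1/6}r\rfloor$. Then
$$\log s=1+4k^4\log k=o(\log^{5/6}r).$$
Let $g=\lfloor r/s\rfloor$, and let $F'$ consist of the first $gs$ elements of $F$ in a fixed order of $A$.

**Random choices.** Given $\beta\in\{0,1\}$, sample the following independently:

1. a uniformly random $J\in[t]^P$;
2. uniformly random strings $X_{p,j}\in\{0,1\}^A$ for all $p$ and $j$, where we write $X_p=(X_{p,1},\dots,X_{p,t})$;
3. a uniformly random bijection $\pi:[g]\times V\to[gs]$, where $[gs]$ is identified with $F'$;
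4. colorings $\sigma_1,\dots,\sigma_g\sim\mathcal D_\beta$.

For $a\in F_p$ let $W(a)=X_{p,J_p}(a)$. Define the masked colors
$$Y(i,v)=W(\pi(i,v))\oplus\sigma_i(v)\qquad\text{for } i\in[g],\ v\in V .$$

**The stream.** The graph $G$ has two *copies* $(a,0),(a,1)$ of each anchor and one vertex for each partner. Each of these vertices also has a private vertex of its own.

In phase $p\in[P]$, the edge $\{(a,X_{p,j}(a)),\,b\}$ arrives for every $j\in[t]$ and every $(a,b)\in E_{p,j}$. For $a\in F$, we call the copy $(a,W(a))$ *marked*.

For $a=\pi(i,v)$ and $\gamma\in\{0,1\}$, give the copy $(a,\ \gamma\oplus Y(i,v)\oplus1)$ the name $\langle i,v,\gamma\rangle$. By the definition of $Y$,
$$\langle i,v,\gamma\rangle\text{ is unmarked}\iff\gamma=\sigma_i(v). \tag{4}$$

A final phase presents two kinds of edges.

- Each vertex of $(Z_A\times\{0,1\})\cup Z_B$ is joined to its private vertex.
- For every $i\in[g]$, every edge of $Q$ between a point $x$ and a line $\ell$, and both values of $\gamma$, the vertex $\langle i,x,\gamma\rangle$ is joined to $\langle i,\ell,1-\gamma\rangle$.

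Let $\Delta=\sum_{i=1}^g\mu(Q(\sigma_i))$.

**Claim 10.** *The graph $G$ has both a matching and a vertex cover of size $z+r+\Delta$. With probability $1-o(1)$, we have $\Delta=\beta r/2\pm o(r)$.*

**Proof.** Let $C$ consist of $Z_A\times\{0,1\}$, $Z_B$ and the marked copies. Then $|C|=z+r$. By (H1), $C$ covers all edges of the first $P$ phases. It also covers the edges to private vertices.

By (4), the edges not covered by $C$ form vertex-disjoint copies of the bipartite graphs $Q(\sigma_1),\dots,Q(\sigma_g)$. By König's theorem, they have a matching and a vertex cover of size $\Delta$. Adding $C$ to this cover gives a vertex cover of $G$.

To the matching, add the $z$ edges to private vertices. Also add the $r$ edges given by (H2), which by (H1) join the marked copies to partners outside $Z_B$. All of these edges are vertex-disjoint. This proves the first statement.

We always have $0\le\Delta\le gs/2$. So Theorem 5 gives $\mathbb E\,|\Delta-\beta gs/2|\le2r/\sqrt k$. The second statement foll by Markov's inequality, since $k\to\infty$ and $r-gs<s=o(r)$. ∎

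The graph $G$ need not be bipartite, so we present its bipartite double cover $G^{(2)}$ instead. That is, each edge $\{u,v\}$ is replaced by the two edges $\{u_L,v_R\}$ and $\{v_L,u_R\}$. Both the matching and the vertex cover of Claim 10 double, so
$$\mu(G^{(2)})=2(z+r+\Delta). \tag{5}$$
The graph $G^{(2)}$ has $4(2|A|+|B|)$ vertices.

### 3.3 Bounding what a small space algorithm learns

The argument uses only the following property of the stream.

> **(∗)** Phase $p\le P$ is a function of $(J_{<p},X_p)$, and the final phase is a function of $(J,\pi,Y)$.

Consider a deterministic algorithm with $S$ bits of memory. Let $M_p$ be its state after phase $p$, and let $M=M_P$. We first show that $M$ carries little information about the marks.

**Lemma 11.** $I(W;M\mid J)\le PS/t$.

**Proof.** Let $W_p$ be the restriction of $W$ to $F_p$, and let $X_{-p}$ denote all $X_q$ with $q\ne p$. Given $J$, the strings $W_1,\dots,W_P$ are independent, and $(M,W_{<p})$ is a function of $(M_p,X_{-p})$. The chain rule and the data processing inequality give
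$$I(W;M\mid J)=\sum_p I(W_p;\,M,W_{<p}\mid J)\le\sum_p I(X_{p,J_p};\,M_p\mid J,X_{-p}).$$
By (∗), $M_p$ is a function of $(J_{<p},X_{\le p})$. So the $p$-th term equals
$$\frac1t\sum_{j=1}^t I(X_{p,j};\,M_p\mid J_{<p},X_{<p}).$$
The strings $X_{p,j}$ are independent, so this is at most $I(X_p;M_p\mid J_{<p},X_{<p})/t\le S/t$. ∎

Next we show that limited information about the marks does not help in reading $\beta$ from $(\pi,Y)$. Let $f$ be a nonnegative function on $\{0,1\}^{gs}$. Give each string $x$ the mass $2^{-gs}f(x)$, and independently draw $\pi$ and $\sigma=(\sigma_1,\dots,\sigma_g)\sim\mathcal D_\beta^{\otimes g}$. We write $\mathcal L_\beta(f)$ for the resulting measure of the pair $(\pi,\ (x\circ\pi)\oplus\sigma)$. The following lemma is proved in Appendix A.

**Lemma 12.** *Let $s\le\Lambda\le g/(16k)$. Let $f:\{0,1\}^{gs}\to[0,2^\Lambda]$ have average value at most $1$. Then*
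$$\|\mathcal L_0(f)-\mathcal L_1(f)\|_1\le4g\Big(\frac{8k\Lambda}{g}\Big)^{k/2}+2g\,e^{-g/(8k)} .$$

**Lemma 13.** *Consider a stream satisfying (∗). Suppose that a randomized algorithm with $S$ bits of memory outputs $\beta$ with probability at least $3/5$, for each value of $\beta$. Then*
$$S\ge\frac{t\,r}{P}\cdot2^{-O(\log^{5/6}r)} .$$

**Proof.** Fix the algorithm's random bits so that it succeeds with probability at least $3/5$ when $\beta$ is uniform. Its output is a function of $(M,J,\pi,Y)$. So the laws of this tuple under $\beta=0$ and $\beta=1$ have total variation distance at least $1/5$. We now bound this distance from above.

The law of $(M,J,W)$ does not depend on $\beta$. Let $W'$ be the restriction of $W$ to $F'$, and let
$$f_{M,J}(x)=2^{gs}\Pr[W'=x\mid M,J].$$
Given $(M,J)$, the pair $(\pi,Y)$ has law $\mathcal L_\beta(f_{M,J})$. Since $W'$ is uniform given $J$, Lemma 11 yields
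$$\mathbb E\log f_{M,J}(W')=I(W';M\mid J)\le PS/t .$$
The negative part of $\log f_{M,J}(W')$ has expectation at most $1$, because $y\log(1/y)\le1$ on $[0,1]$. By Markov's inequality, for every $\Lambda>0$,
$$\Pr\big[f_{M,J}(W')>2^\Lambda\big]\le\frac{PS/t+1}{\Lambda}. \tag{6}$$

Take $\Lambda=g^{1-4/k}/(8k)$. Our choice of $k$ gives $\Lambda=r\cdot2^{-O(\log^{5/6}r)}$, and $s\le\Lambda\le g/(16k)$ for large $r$.

Split $f_{M,J}=f'+f''$, where $f'$ keeps the values that are at most $2^\Lambda$. Lemma 12 gives
$$\|\mathcal L_0(f')-\mathcal L_1(f')\|_1\le4/g+2g\,e^{-g/(8k)}=o(1).$$
The expected total mass of $\mathcal L_\beta(f'')$ is the probability in (6). Therefore
$$\frac15\le\frac{PS/t+1}{\Lambda}+o(1),$$
which gives $S=\Omega(t\Lambda/P)$. ∎

**Proof of Theorem 1.** *Setting parameters.* Choose $h\ge2$ with $1/(7h)<\epsilon$, and use the host of Section 3.1. Let $w$ be the largest multiple of $1/\delta$ for which $G^{(2)}$ has at most $n$ vertices, and pad with isolated vertices.

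We have $\log|T|=\Theta_\epsilon(w\log w)$, so $w=\Theta_\epsilon(\log n/\log\log n)$. Increasing $w$ by $1/\delta$ multiplies $|T|$ by $w^{O_\epsilon(1)}$. Hence
$$r\ge n/\log^{O_\epsilon(1)}n,\qquad t=n^{\Omega_\epsilon(1/\log\log n)} .$$

*The gap.* By (2), (3), (5) and Claim 10, with probability $1-o(1)$,
$$\mu(G^{(2)})=\frac{2|T|}3\cdot\begin{cases}6h+1+o(1)&\text{if }\beta=0,\\ 7h-o(1)&\text{if }\beta=1.\end{cases}$$
Since $(6h+1)/(7h)<6/7+\epsilon$, comparing the estimate with a fixed threshold recovers $\beta$ with probability at least $2/3-o(1)$. Lemma 13 now gives
$$S\ge n^{1+\Omega_\epsilon(1/\log\log n)}\cdot2^{-O(\log^{5/6}n)}=n^{1+\Omega_\epsilon(1/\log\log n)} .\qquad∎$$

**Proof of Theorem 3.** The given graph is a host with $P=1$. Its sides are $A$ and $B$, and its induced matchings are the bundles. Let $Z_A$ and $Z_B$ be the vertices missed by the matching with index $J_1$, and let $F=A\setminus Z_A$. Property (H1) holds because this matching is induced, and (H2) and (H3) are clear.

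Here $r=\rho N$ and $z=3(1-\rho)N$. The ratio between the two values of $\mu(G^{(2)})$ tends to
$$\frac{z+r}{z+3r/2}=1-\frac{\rho}{6-3\rho}<1-\frac\rho7 .$$
So the estimate recovers $\beta$ with probability at least $2/3-o(1)$, and Lemma 13 applies. ∎

## 4 Vertex arrivals

The stream of Section 3.2 departs from the vertex arrival model in two ways. Partners receive edges in the final phase, and gadget edges join anchor copies to each other. We remove both features at a small cost in the ratio. We keep the host of Section 3.1, in which all edges of a partner belong to one phase. We also keep the random choices and the names $\langle i,v,\gamma\rangle$.

**The stream.** The side that is known in advance consists of $A\times\{0,1\}$ and one vertex $b^\circ$ for each partner $b$. Each partner $b$ arrives in its phase with the same edges as before, together with an edge to $b^\circ$. In the final phase the following vertices arrive.

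- For each vertex of $Z_A\times\{0,1\}$, and for each $b^\circ$ with $b\notin Z_B$, a new vertex arrives that is adjacent only to it.
- For each $i\in[g]$, each line $\ell$ and each $\gamma\in\{0,1\}$, a new vertex $[i,\ell,\gamma]$ arrives. It is adjacent to $\langle i,\ell,1-\gamma\rangle$, and to $\langle i,x,1-\gamma\rangle$ for every point $x$ on $\ell$.

The resulting graph $G'$ is bipartite, and its stream satisfies (∗).

**Claim 14.** $\mu(G')=2|Z_A|+|B|+r+gs/2+\Delta$.

**Proof.** Let $C$ be the set of vertices in the left column of the table. The right column matches them to distinct vertices outside $C$.

| Vertices of $C$ | Matched to |
|---|---|
| $Z_A\times\{0,1\}$ | their new neighbors of degree one |
| $b\in Z_B$ | $b^\circ$ |
| $b^\circ$ with $b\notin Z_B$ | its new neighbor of degree one |
| marked copies | partners outside $Z_B$, by (H2) |
| $[i,\ell,1-\sigma_i(\ell)]$ | $\langle i,\ell,\sigma_i(\ell)\rangle$ |

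Thus $|C|=2|Z_A|+|B|+r+gs/2$.

By (H1) and (4), the edges not covered by $C$ are exactly those joining $[i,\ell,\sigma_i(\ell)]$ to $\langle i,x,\sigma_i(x)\rangle$, where $x$ lies on $\ell$ and $\sigma_i(x)\ne\sigma_i(\ell)$. They form disjoint copies of the graphs $Q(\sigma_i)$, and they touch no vertex in the table. Hence $\mu(G')=|C|+\Delta$. ∎

**Proof of Theorem 2.** By (2) and Claims 10 and 14, with probability $1-o(1)$,
$$\mu(G')=\frac{|T|}3\cdot\begin{cases}9h-2\pm o(1)&\text{if }\beta=0,\\ 10h-3\pm o(1)&\text{if }\beta=1.\end{cases}$$
Choose $h$ so that $(9h-2)/(10h-3)<9/10+\epsilon$. The graph $G'$ has $O(h|T|)$ vertices. Choosing $w$ and applying Lemma 13 as in the proof of Theorem 1 gives the result. ∎

## Appendix A. Proof of Lemma 12

For a real function $\varphi$ on a Boolean cube, write $\hat\varphi(U)=\mathbb E_x[\varphi(x)\chi_U(x)]$, where $\chi_U(x)=(-1)^{\sum_{i\in U}x_i}$. Norms of functions are taken with respect to the uniform probability measure.

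We use the hypercontractive inequality [O'D14, Chapter 9]. For every $\rho\in[0,1]$,
$$\sum_U\rho^{|U|}\hat\varphi(U)^2\le\|\varphi\|_{1+\rho}^2 .$$

**Claim 15.** *If $0\le\varphi\le2^\Lambda$ and $1\le\ell\le\Lambda$, then*
$$\sum_{|U|=\ell}\hat\varphi(U)^2\le(4\Lambda/\ell)^\ell\,(1+\mathbb E\varphi)^2 .$$

**Proof.** Take $\rho=\ell/\Lambda$. Then
$$\|\varphi\|_{1+\rho}^{1+\rho}\le2^{\Lambda\rho}\,\mathbb E\varphi\le2^\ell(1+\mathbb E\varphi).$$
The right side is at least $1$, so it also bounds $\|\varphi\|_{1+\rho}$. Apply hypercontractivity and divide by $\rho^\ell$. ∎

**Proof of Lemma 12.** We change the distribution of $\sigma_i$ from $\mathcal D_0$ to $\mathcal D_1$ for one index $i$ at a time. Let $\zeta=8k\Lambda/g\le1/2$. It suffices to show that each step changes the measure of $(\pi,Y)$ by at most $4\zeta^{k/2}+2e^{-g/(8k)}$ in $\ell_1$ norm. Fix the step $i$.

*Conditioning on the other gadgets.* Call an index $i'\ne i$ *erased* if the first case in the definition of $\mathcal D_\beta$ is used to generate $\sigma_{i'}$. Otherwise call it *kept*. Indices are erased independently with probability $1/k$. Condition on:

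- the set $\mathcal E$ of erased indices;
- the positions $\pi(i',v)$ for all kept $i'$ and all $v\in V$;
- the values of $x$ at those positions.

The set $R$ of remaining positions has size $s(|\mathcal E|+1)$. Let $\varphi:\{0,1\}^R\to[0,2^\Lambda]$ be the corresponding restriction of $f$. By the triangle inequality, it suffices to bound the difference for each such conditioning and then average, with the fixed values of $x$ taken uniformly at random. For every $\mathcal E$ and every choice of kept positions, the average of $\mathbb E\varphi$ is at most $1$.

Under this conditioning, $\psi=\pi(i,\cdot)$ is a uniformly random injection from $V$ into $R$. The kept blocks of $Y$ depend only on the fixed bits and their own colorings. The erased blocks of $Y$ are uniform and independent of everything else. Given $\psi$, the rest of $\pi$ is uniform. So the only part of the measure that changes is that of $(\psi,Y(i,\cdot))$.

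*Fourier expansion.* Fix $\psi$. The difference between the two densities of $Y(i,\cdot)$ has, at $U\subseteq V$, the Fourier coefficient
$$\hat\varphi(\psi(U))\cdot\big(\mathbb E_{\mathcal D_0}\chi_U-\mathbb E_{\mathcal D_1}\chi_U\big).$$
By Theorem 5, the second factor vanishes when $|U|\le k$. Its absolute value is always at most $2$. By Cauchy–Schwarz and Parseval, the $\ell_1$ difference averaged over $\psi$ is at most
$$2\Big(\mathbb E_\psi\sum_{|U|>k}\hat\varphi(\psi(U))^2\Big)^{1/2}
=2\Bigg(\sum_{\ell=k+1}^{s}\frac{\binom s\ell}{\binom{|R|}\ell}\sum_{U'\subseteq R,\ |U'|=\ell}\hat\varphi(U')^2\Bigg)^{1/2}. \tag{7}$$

*Many erased indices.* Suppose that $|\mathcal E|+1\ge g/(2k)$, so that $4s\Lambda/|R|\le\zeta$. We have $\binom s\ell\le s^\ell$ and $\binom{|R|}\ell\ge(|R|/\ell)^\ell$. Claim 15 applies because $\ell\le s\le\Lambda$. So (7) is at most
$$2(1+\mathbb E\varphi)\Big(\sum_{\ell>k}\zeta^\ell\Big)^{1/2}\le2(1+\mathbb E\varphi)\,\zeta^{k/2}.$$
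On average this is at most $4\zeta^{k/2}$.

*Few erased indices.* The variable $|\mathcal E|+1$ stochastically dominates a binomial variable with parameters $g$ and $1/k$. By the Chernoff bound, $|\mathcal E|+1<g/(2k)$ has probability at most $e^{-g/(8k)}$. In this case we use the trivial bound $2\,\mathbb E\varphi$ on the difference, which is at most $2$ on average.

Adding the two cases and summing over the $g$ steps proves the lemma. ∎
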